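\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\title{Quantization and Harnack inequality for the prescribed $Q$-curvature equation without volume bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{cor}[trm]{Corollary}
\newenvironment{rmk}{\medskip\noindent\emph{Remark.}}{\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\maketitle

\begin{abstract}
We describe the solutions of $(-\Delta)^mu=Ve^{2mu}$ on open domains of $\R^{2m}$, with $V$ positive and Lipschitz, assuming no bound on the volume or on derivatives of $u$. If $M=2+\|u^-\|_{L^1}$, then locally, up to a bounded error, $u$ consists of a function with Lipschitz constant $CM$ and at most $CM$ spherical bubbles at mutual distance at least $c/M$. These bounds are optimal. We deduce a sharp $\sup+\inf$ inequality in every even dimension; for $m\ge2$ it differs from that of Brezis, Li and Shafrir by a logarithmic term which cannot be removed. We also prove that the $Q$-curvature remains quantized, with exponentially small error, when the number of bubbles diverges, and that solutions of the polyharmonic obstacle problem occur as blow-up limits.
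\end{abstract}

\section{Introduction}

Let $m\ge1$, $n:=2m$, and let $\Omega\subset\R^n$ be open. We study the equation
\begin{equation}\label{eq}
(-\Delta)^m u=Ve^{nu}\quad\text{in }\Omega,
\end{equation}
which says that the metric $e^{2u}|dx|^2$ has $Q$-curvature $V$. Its basic solutions are the spherical bubbles
\begin{equation}\label{bubble}
\eta_{\ve,z}(x):=\log\frac{2\ve}{\ve^2+|x-z|^2},\qquad \ve>0,\ z\in\R^n.
\end{equation}
They solve \eqref{eq} on $\R^n$ with $V\equiv(n-1)!$ and have total curvature $\Lambda_1:=(n-1)!\vol(S^n)$. Blow-up analysis asks to what extent a sequence $(u_k)$ of solutions, with curvatures $V_k\to V_0>0$, is made of such bubbles. It is normally carried out under the volume bound
\begin{equation}\label{volume}
\int_\Omega e^{nu_k}dx\le C.
\end{equation}

For $m=1$, Brezis and Merle \cite{BM} proved that under \eqref{volume} blow-up is confined to finitely many points, and Li and Shafrir \cite{LS} that each of them carries a multiple of $\Lambda_1$. Y.Y.~Li \cite{Li} showed that there is a single bubble at each point if $V_k$ is uniformly Lipschitz and the boundary oscillation of $u_k$ is bounded. A central tool in this theory, and one that does not need \eqref{volume}, is the Harnack inequality introduced by Shafrir \cite{sha}. Its sharp form,
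\begin{equation}\label{BLS}
\sup_Ku+\inf_\Omega u\le C\qquad\text{for } K\subset\Omega\text{ compact},
\end{equation}
is due to Brezis, Li and Shafrir \cite{BLS} for Lipschitz $V$, and to Chen and Lin \cite{CL} for a larger class.

\medskip

For $m\ge2$, Adimurthi, Robert and Struwe \cite{ARS} and Martinazzi \cite{mar3} showed that under \eqref{volume} a non-compact sequence behaves like $\beta_k\varphi$, with $\beta_k\to\infty$ and $\varphi\le0$ polyharmonic. On the zero set of $\varphi$ quantization can fail, see also \cite{HIM}. Robert \cite{rob} for $m=2$, and Martinazzi \cite{mar4} for every $m$, recovered quantization by adding to \eqref{volume} a bound on $\Delta u_k$ in $L^1$ of some ball, and the bound
\begin{equation}\label{Delta-}
\|(\Delta u_k)^-\|_{L^1(\Omega)}\le C.
\end{equation}
Here and below $f^-:=\max\{-f,0\}$. Theorem 2 of \cite{mar4} shows that the bubbles are isolated if $V_k$ converges in $C^1$ and $\nabla u_k$ is bounded in $L^1$. Later Hyder \cite{hyd} proved quantization away from the zero set of $\varphi$, again under \eqref{volume}. On closed manifolds see \cite{DR}, \cite{mal}. To our knowledge no analogue of \eqref{BLS} for general solutions is known when $m\geq2$.

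\medskip

The bound \eqref{volume} excludes many solutions. For instance, if $m=1$ and $f_k(z):=e^k(e^{kz}-1)$, then $u_k:=\log\frac{2|f_k'|}{1+|f_k|^2}$ solves \eqref{eq} with $V\equiv1$. It has a bubble at each of the points $2\pi ij/k$, $j\in\mathbb{Z}$, and $u_k/k\to-1-|\mathrm{Re}\,z|$. Solutions whose mass diverges along a curve also appear in boundary value problems \cite{KPV}.

Our main result describes an arbitrary solution of \eqref{eq}. We only require that $V$ be Lipschitz, with
\begin{equation}\label{V}
A^{-1}\le V\le A,\qquad|\nabla V|\le A\quad\text{in }\Omega.
\end{equation}

\begin{trm}\label{trm1}
Let $\Omega$ be bounded and let $\Omega_0\subset\subset\Omega$ be open. There are $c,C>0$, depending only on $m$, $A$, $\Omega_0$ and $\Omega$, with the following property. Let $u\in C^{2m}(\Omega)$ solve \eqref{eq} with $V$ as in \eqref{V}, and let $M$ be any number such that
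$$2+\int_\Omega u^-dx\le M<\infty.$$
Then for every ball $B_r(z)\subset\Omega_0$
\begin{equation}\label{morrey}
\int_{B_r(z)}e^{nu}dx+r^{1-n}\int_{B_r(z)}|\nabla u|dx\le C(1+Mr).
\end{equation}
Moreover there are a function $\psi\in C^1(\R^n)$ with
\begin{equation}\label{psi}
|\nabla\psi|\le CM,\qquad -CM\le\psi\le\log M+C,
\end{equation}
and $N\le CM$ disjoint balls $D_i=B_{c/M}(x_i)\subset\Omega$ (possibly $N=0$), such that $\ve_i:=e^{-u(x_i)}\le1/M$ and:
\begin{itemize}
\item[(a)] $|u-\psi|\le C$ in $\Omega_0\setminus\bigcup_iD_i$;
\item[(b)] $|u-\eta_{\ve_i,x_i}|\le C$ in $D_i$, and $|\psi(x_i)-\log(M^2\ve_i)|\le C$;
\item[(c)] $\big|\int_{D_i}Ve^{nu}dx-\Lambda_1\big|\le C\sqrt{M\ve_i}$.
\end{itemize}
In particular $\|u\|_{L^\infty(\Omega_0)}\le CM$.
\end{trm}

Estimate \eqref{morrey} says that, after magnification by the factor $M$, every solution satisfies the volume bound and the gradient bound which are assumed in \cite[Theorem 2]{mar4}. The right-hand side of \eqref{morrey}, the Lipschitz constant of $\psi$, the number of bubbles and their separation are all of optimal order. This is shown by the example above for $m=1$, and in Section \ref{sec5} for $m\ge2$. As far as we know Theorem \ref{trm1} is new also for $m=1$.

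The first consequence is the sharp Harnack inequality in higher dimension.

\begin{trm}\label{trm2}
Let $\Omega$ be bounded and $K\subset\Omega$ compact. If $u\in C^{2m}(\Omega)$ is bounded from below and solves \eqref{eq} with $V$ as in \eqref{V}, then
\begin{equation}\label{harnack}
\sup_Ku+\inf_\Omega u\le\log\big(2+|\inf_\Omega u|\big)+C,\qquad C=C(m,A,K,\Omega).
\end{equation}
For every $m\ge2$ this is optimal: there are radial solutions $u_k$ of $(-\Delta)^mu_k=e^{nu_k}$ in $B_1$ with $\inf_{B_1}u_k\to-\infty$ and
\begin{equation}\label{sharp}
u_k(0)+\inf_{B_1}u_k\ge\log\big(2+|\inf_{B_1}u_k|\big)-C.
\end{equation}
\end{trm}

Thus \eqref{BLS} is false in every even dimension $n\ge4$, even for constant $V$, and it fails by exactly a logarithm. The reason is that a bubble can sit at a local minimum of the polyharmonic part of $u$, as it does in the examples of Hyder and Martinazzi \cite{HM} in dimension $6$.

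\medskip

We now turn to sequences. Set $\gamma:=\Lambda_1/2$. For a measure $\sigma$ and a vector field $X$ write
$$L\sigma(x):=\int\log\frac1{|x-y|}d\sigma(y),\qquad K_X(x,y):=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.$$
Then $(-\Delta)^mL\sigma=\gamma\sigma$, see \cite[Proposition 22]{mar1}.

\begin{trm}\label{trm3}
Let $u_k\in C^{2m}(\Omega)$ solve \eqref{eq} with $V=V_k$, where $V_k\to V_0>0$ in $C^1_{\loc}(\Omega)$. Let $\beta_k\ge1$ be such that $u_k^-/\beta_k$ is bounded in $L^1_{\loc}(\Omega)$. Up to a subsequence one of the following holds:
\begin{itemize}
\item[(i)] $(\beta_k)$ is bounded and $(u_k)$ converges in $C^{2m-1}_{\loc}(\Omega)$;
\item[(ii)] $\beta_k\to\infty$, and there are a locally Lipschitz function $\varphi\le0$ and a Radon measure $\nu\ge0$ such that
$$\frac{u_k}{\beta_k}\to\varphi\ \text{ in }L^p_{\loc}(\Omega)\text{ for all }p<\infty,\qquad\frac{V_ke^{nu_k}}{\beta_k}dx\rightharpoonup\gamma\nu=(-\Delta)^m\varphi.$$
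\end{itemize}
In case (ii), for every open set $\Omega_0\subset\subset\{\varphi<0\}$ there are $c>0$ and finite sets $S_k\subset\Omega$, whose points are at mutual distance at least $c/\beta_k$, such that for $r_k:=e^{-c\beta_k}$ and $k$ large
\begin{equation}\label{quant}
\sum_{x\in S_k}\bigg|\int_{B_{r_k}(x)}V_ke^{nu_k}dy-\Lambda_1\bigg|+\int_{\Omega_0\setminus\bigcup_{x\in S_k}B_{r_k}(x)}e^{nu_k}dy\le e^{-c\beta_k},
\end{equation}
and $u_k(x)=\beta_k(|\varphi(x)|+o(1))$ uniformly for $x\in S_k$.

Moreover $\nu$ is in equilibrium. If $X\in C_c^\infty(\Omega,\R^n)$, and $\chi\in C_c^\infty(\Omega,[0,1])$ equals $1$ near the support of $X$, then
\begin{equation}\label{equil}
\iint K_X\,d(\chi\nu)\,d(\chi\nu)=2\int X\cdot\nabla\big(\varphi-L(\chi\nu)\big)\,d\nu.
\end{equation}
\end{trm}

The condition on $\beta_k$ is a normalization: on any $\Omega'\subset\subset\Omega$ one may take $\beta_k=1+\|u_k^-\|_{L^1(\Omega')}$. The limit $\varphi$ can vanish identically, for instance if $\beta_k$ is taken too large. The number of points of $S_k$ can be of order $\beta_k$, and still the \emph{total} error in \eqref{quant} is exponentially small. Identity \eqref{equil} is a weak form of $\nu\nabla\varphi=0$, similar to the condition found by Sandier and Serfaty \cite{SS} for limiting Ginzburg--Landau vorticities. Under \eqref{volume} we have $\nu=0$, and we are back in the situation of \cite{ARS}, \cite{mar3} and \cite{hyd}.

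For positive curvatures converging in $C^1$, the last of the three integral hypotheses of \cite[Theorem 1]{mar4} is therefore enough for quantization:

\begin{cor}\label{cor}
Let $\Omega$ be connected, let $u_k$ and $V_k$ be as in Theorem \ref{trm3}, and assume \eqref{Delta-}. Then for any ball $B\subset\subset\Omega$ one can take $\beta_k=1+\|u_k\|_{L^1(B)}$, and in case (ii) $\varphi<0$ in $\Omega$. In particular \eqref{quant} holds for every $\Omega_0\subset\subset\Omega$.
\end{cor}

For $m\ge2$ the volume can diverge under these assumptions, see Section \ref{sec5}. Unlike \cite{mar4}, we do not treat curvatures which change sign or are merely continuous.

Our last result produces many limits with $\nu\neq0$. Its hypotheses say that $\varphi$ solves the polyharmonic obstacle problem (compare \cite{CF}) with a constant obstacle.

\begin{trm}\label{trm4}
Let $m\ge2$ and let $\Omega$ be bounded. Let $\varphi$ be continuous in a neighbourhood of $\overline\Omega$ and negative on $\overline\Omega$. Assume that the set $\Gamma$ of minimum points of $\varphi|_{\overline\Omega}$ is contained in $\Omega$, and that $(-\Delta)^m\varphi$ is a non-zero, non-negative measure supported in $\Gamma$. Then there are $\beta_k\to\infty$ and solutions $u_k$ of \eqref{eq}, with curvatures $V_k\to(n-1)!$ in $C^1(\overline\Omega)$, such that $u_k/\beta_k\to\varphi$ in $L^1(\Omega)$.
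\end{trm}

The proofs use neither moving planes nor the classification of entire solutions. They start from the Pohozaev identity for integral equations \cite{xu}, written for a general vector field by means of the symmetrization familiar from vortex dynamics \cite{sch}. The key step is Proposition \ref{key}, where we test this identity with the fields $(x+\xi)/(r^2+|x|^2)$ and optimize in $\xi$. These fields replace the test functions $1/(x-z)$ in the loop equations for one-dimensional log-gases \cite{joh}.

\medskip

Theorems \ref{trm1}, \ref{trm2}, \ref{trm3} and \ref{trm4} are proved in Sections \ref{sec2}, \ref{sec3}, \ref{sec4} and \ref{sec5} respectively, and Section \ref{sec6} lists some questions. We write $C$ for constants whose value may vary, and which never depend on $u$, $M$ or $k$.

\section{Proof of Theorem \ref{trm1}}\label{sec2}

Set $d:=\frac1{10}\min\{1,\dist(\Omega_0,\de\Omega)\}$ and $\Omega_j:=\{x:\dist(x,\Omega_0)<jd\}$ for $1\le j\le7$. Multiplying $M$ by a fixed constant only changes $c$ and $C$ in the statement, so we assume $M\ge4/d$. Fix $\chi\in C_c^\infty(\Omega,[0,1])$ with $\chi=1$ on $\Omega_7$, and define
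$$d\mu:=\gamma^{-1}\chi^{2n}Ve^{nu}dx,\qquad h:=u-L\mu.$$
With this normalization a bubble has mass $2$.

\begin{prop}\label{dec}
We have $\mu(\R^n)\le CM$ and $\|h\|_{C^2(\Omega_6)}\le CM$.
\end{prop}

\begin{proof}
Let $J:=\int\chi^{2n}e^{nu}dx$. Test \eqref{eq} with $\chi^{2n}$, and use $|\Delta^m\chi^{2n}|\le C\chi^n$, $u^+\le e^{nu/2}$ and the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{test}
J\le C\int\chi^n|u|dx,\qquad\int\chi^nu^+dx\le CJ^{1/2}.
\end{equation}
Hence $J\le CM+CJ^{1/2}$, so that $J\le CM$ and $\|u\|_{L^1(\Omega_7)}\le CM$. By Fubini's theorem also $\|L\mu\|_{L^1(\Omega_7)}\le CM$. Since $\Delta^mh=0$ in $\Omega_7$, interior estimates for polyharmonic functions conclude the proof.
\end{proof}

\begin{prop}\label{poho}
Let $\sigma\ge0$ be a measure with bounded, compactly supported density. Assume that in an open set $U$ the density equals $e^{n(L\sigma+H)}$, with $H$ locally Lipschitz. Then for every Lipschitz vector field $X$ with compact support in $U$
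\begin{equation}\label{virial}
\iint K_X\,d\sigma d\sigma=\frac2n\int\diver X\,d\sigma+2\int X\cdot\nabla H\,d\sigma.
\end{equation}
\end{prop}

\begin{proof}
We have $L\sigma\in C^1(\R^n)$, and integration by parts gives
$$\int\diver X\,d\sigma+n\int X\cdot(\nabla L\sigma+\nabla H)\,d\sigma=0.$$
Since $\nabla L\sigma(x)=-\int\frac{x-y}{|x-y|^2}d\sigma(y)$, exchanging $x$ and $y$ shows that $\int X\cdot\nabla L\sigma\,d\sigma=-\frac12\iint K_X\,d\sigma d\sigma$.
\end{proof}

\begin{prop}\label{key}
For every $z\in\Omega_4$ and $r>0$
\begin{equation}\label{keyest}
\int\frac{r\,d\mu(x)}{r^2+|x-z|^2}+\bigg|\int\frac{(x-z)\,d\mu(x)}{r^2+|x-z|^2}\bigg|\le C\Big(M+\frac1r\Big).
\end{equation}
\end{prop}

\begin{proof}
Translate so that $z=0$, and set
$$a(x):=r^2+|x|^2,\quad p:=\int\frac{d\mu}a,\quad q:=\int\frac{x}{a}\,d\mu,\quad\xi:=-\frac{2q}p,\quad Y(x):=\frac{x+\xi}{a(x)}.$$
The point $q/p$ lies in the convex hull of $\Omega$, hence $|\xi|\le C$.

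\medskip

\noindent\emph{Step 1.} For $x\ne y$ write $a=a(x)$, $b=a(y)$, $s=x+y$ and $e=\frac{x-y}{|x-y|}$. Then $a-b=|x-y|\,s\cdot e$ and
$$ab\,\big(Y(x)-Y(y)\big)=\frac{a+b}2(x-y)-\frac{a-b}2(s+2\xi).$$
Therefore
\begin{align*}
ab\,K_Y(x,y)&=\frac{a+b}2-\frac12\big((s+\xi)\cdot e\big)^2+\frac12(\xi\cdot e)^2\\
&\ge\frac{a+b}2-\frac12|s+\xi|^2=r^2-x\cdot y-\xi\cdot(x+y)-\frac12|\xi|^2.
\end{align*}
Divide by $ab$ and integrate. By the choice of $\xi$,
\begin{equation}\label{lower}
\iint K_Y\,d\mu d\mu\ge r^2p^2-|q|^2-2p\,\xi\cdot q-\frac12|\xi|^2p^2=r^2p^2+|q|^2.
\end{equation}

\noindent\emph{Step 2.} Fix $\zeta\in C_c^\infty(\Omega_6,[0,1])$ with $\zeta=1$ on $\Omega_5$. We apply \eqref{virial} with $\sigma=\mu$, $H=h+\frac1n\log(V/\gamma)$ and $X=\zeta Y$. The field $(1-\zeta)Y$ vanishes on $B_d(0)$, so its Lipschitz constant on $\R^n$ is at most $C$. Hence \eqref{lower} and Proposition \ref{dec} give
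$$\iint K_X\,d\mu d\mu\ge r^2p^2+|q|^2-CM^2.$$
Next, $\diver Y=\frac na-\frac{2x\cdot(x+\xi)}{a^2}\le\frac na+\frac{|\xi|}{ra}$ and $|\xi|p=2|q|$, so that
$$\int\diver X\,d\mu\le np+\frac{2|q|}r+CM.$$
The field $F:=\zeta\nabla h$, extended by zero, satisfies $|F|\le CM$ and $|F(x)-F(0)|\le CM|x|$. Thus
$$\int X\cdot\nabla h\,d\mu=F(0)\cdot q+\int\frac{x\cdot(F-F(0))}{a}d\mu+\int\frac{\xi\cdot F}a\,d\mu\le CM|q|+CM^2.$$
Finally $2|x|\le1+a$ gives $\int X\cdot\nabla\log V\,d\mu\le C(p+M+|q|)$. Altogether
$$(rp)^2+|q|^2\le C\Big(M+\frac1r\Big)(rp+|q|)+CM^2,$$
which implies \eqref{keyest}.
\end{proof}

Proposition \ref{key} will reduce the problem, at scale $1/M$, to the situation of the next proposition. This is a version for integral equations of the estimate of Y.Y.~Li \cite{Li}; for a fourth order mean field equation see \cite{LW}.

\begin{prop}\label{local}
Let $w$ be Lipschitz on $B_4$, and let $\sigma$ be the restriction of $e^{nw}dx$ to $B_4$. Assume that $\sigma(B_4)\le C_0$ and that $H:=w-L\sigma$ satisfies $|\nabla H|\le C_0$ in $B_3$. There are $\rho\in(0,\frac14]$, $\lambda_0$ and $C$, depending only on $n$ and $C_0$, with the following property. If $w(0)\ge\lambda_0$, then there is $x_1\in B_{\rho/4}$ such that $\ve:=e^{-w(x_1)}\le e^{-w(0)}$ and
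$$|w-\eta_{\ve,x_1}|\le C\ \text{ in }B_\rho(x_1),\qquad|\sigma(B_\rho(x_1))-2|\le C\sqrt\ve.$$
\end{prop}

\begin{proof}
\emph{Step 1.} For $z\in B_1$ and $0<r\le1$ set $T(z,r):=\int_{|x-z|\geq r}\frac r{|x-z|}d\sigma(x)$. We claim that
\begin{equation}\label{P}
\sigma(B_r(z))\,\big|\sigma(B_r(z))-2\big|\le C_1\big(T(z,r)+r\big).
\end{equation}
Let $Y(x):=(x-z)\min\{1,r/|x-z|\}$. Then $K_Y=1$ on $B_r(z)\times B_r(z)$, while elsewhere
$$|K_Y(x,y)|\le\frac{2r}{\max\{|x-z|,|y-z|\}}.$$
Also $\diver Y=n$ in $B_r(z)$, and $\diver Y=(n-1)r/|x-z|$ outside. Take $\zeta\in C_c^\infty(B_3,[0,1])$ with $\zeta=1$ on $B_{5/2}$. Since $|Y|\le r$ and $(1-\zeta)Y$ has Lipschitz constant at most $Cr$, identity \eqref{virial} with $X=\zeta Y$ gives \eqref{P}.

By Fubini's theorem $\int_0^1T(z,r)\frac{dr}r\le C_0$. Given $\delta\in(0,1)$, set $\theta:=e^{-C_0/\delta}$. It follows that for every $\tau\in(0,\delta]$
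\begin{equation}\label{pigeon}
\text{there is }r\in[\theta\tau,\tau]\text{ with }\ \sigma(B_r(z))\,\big|\sigma(B_r(z))-2\big|\le2C_1\delta.
\end{equation}

\noindent\emph{Step 2.} Let $x_0\in B_1$ and $0<\tau\le1$ satisfy $\tau e^{w(x_0)}\ge4$. Let $x_1$ maximize $(\tau-|x-x_0|)e^{w(x)}$ on $\overline{B_\tau(x_0)}$, and set $\ell:=\tau-|x_1-x_0|$, $\ve:=e^{-w(x_1)}$. Then $w(x_1)\ge w(x_0)$ and
\begin{equation}\label{select}
\ell/\ve\ge\tau e^{w(x_0)}\ge4,\qquad e^w\le2/\ve\ \text{ in }B_{\ell/2}(x_1).
\end{equation}
For $x\in B_\ve(x_1)$ we split $\int|x-y|^{-1}d\sigma(y)$ at $|x-y|=\ve$ and obtain $|\nabla w(x)|\le C/\ve$. Hence there is $c_0=c_0(n,C_0)\in(0,1)$ such that
\begin{equation}\label{c0}
\sigma(B_\tau(x_0))\ge\sigma(B_\ve(x_1))\ge c_0.
\end{equation}

\noindent\emph{Step 3.} Fix $\delta$ with $2C_1\delta<c_0^2/4$, and set $\rho:=\theta\delta/4$. For the radius $r$ given by \eqref{pigeon}, either $\sigma(B_r(z))<c_0$ or $|\sigma(B_r(z))-2|<c_0/4$.

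Let $\lambda_0$ be large, and let $x_1$ and $\ve\le e^{-\lambda_0}$ be given by Step 2 with $x_0=0$ and $\tau=\rho/4$. Write $\mathcal B_t:=B_t(x_1)$. Applying \eqref{pigeon} with $\tau=\delta$ and with $\tau=\ve/\theta$, and using \eqref{c0}, we get
\begin{equation}\label{twosided}
2-\frac{c_0}4<\sigma(\mathcal B_{\ve/\theta})\le\sigma(\mathcal B_{4\rho})<2+\frac{c_0}4.
\end{equation}
If $2\ve/\theta\le|x-x_1|\le2\rho$, the ball with centre $x$ and radius $|x-x_1|/2$ lies in $\mathcal B_{4\rho}\setminus\mathcal B_{\ve/\theta}$, so it has mass less than $c_0$. By Step 2 it follows that $|x-x_1|e^{w(x)}<8$. In $\mathcal B_{2\ve/\theta}$ we have $e^w\le2/\ve$ by \eqref{select}, provided $\lambda_0$ is large. Therefore
\begin{equation}\label{weak}
e^{w(x)}\le\frac C{s(x)}\ \text{ in }\mathcal B_{2\rho},\qquad s(x):=\max\{|x-x_1|,\ve\}.
\end{equation}

\noindent\emph{Step 4.} Let $x\in\mathcal B_\rho$ and $s=s(x)$. For every $y\neq x$
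$$\frac12\le\frac{\max\{s,|y-x_1|\}}{|x-y|}\le1+\frac s{|x-y|},$$
and $e^{nw}\le Cs^{-n}$ in $B_{s/2}(x)$ by \eqref{weak}. Hence $L\sigma(x)=-\int\log\max\{s,|y-x_1|\}\,d\sigma(y)+O(1)$. Subtracting the same formula for $x=x_1$, we obtain
\begin{equation}\label{rep}
w(x)=\log\frac1\ve-\int_\ve^{s(x)}\sigma(\mathcal B_t)\frac{dt}t+O(1)\quad\text{in }\mathcal B_\rho.
\end{equation}
By \eqref{twosided}, $\sigma(\mathcal B_t)\ge7/4$ for $t\ge\ve/\theta$. So \eqref{rep} gives $e^w\le C\ve^{3/4}s^{-7/4}$, and for $\ve\le r\le\rho$
$$\sigma(\mathcal B_\rho\setminus\mathcal B_r)\le C(\ve/r)^{3n/4}\le C\ve/r,\qquad T(x_1,r)\le C(\ve/r+r).$$
Now \eqref{P} and \eqref{c0} yield $|\sigma(\mathcal B_r)-2|\le C(\ve/r+r)$. Inserting this into \eqref{rep} gives $w=\log(\ve/s^2)+O(1)$, which is the first claim. Taking $r=\sqrt\ve$ gives the second.
\end{proof}

\noindent\emph{Proof of Theorem \ref{trm1}.} For $r>0$ set $v_r(x):=-\frac12\int\log(r^2+|x-y|^2)d\mu(y)$. Then
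\begin{equation}\label{split}
u(x)=v_r(x)+h(x)+\frac12\int\log\Big(1+\frac{r^2}{|x-y|^2}\Big)d\mu(y).
\end{equation}
By Propositions \ref{dec} and \ref{key}, for $z\in\Omega_4$ we have
$$|\nabla(v_r+h)(z)|\le C(M+1/r),\qquad\mu(B_r(z))\le C(1+Mr).$$
The $x$-gradient of the integrand in \eqref{split} has length $\frac{2r^2}{|x-y|(r^2+|x-y|^2)}$, and its average over $x\in B_r(z)$ is at most $\frac{Cr}{r^2+|z-y|^2}$. Using \eqref{keyest} once more, we obtain \eqref{morrey}.

Let $\psi:=v_{1/M}+h$. In $\Omega_4$ we have $|\nabla\psi|\le CM$ and $-CM\le\psi\le u$. Since $\mu(B_{1/M}(z))\le C$, this implies $\psi\le\log M+C$ in $\Omega_3$.

For $z\in\Omega_1$ let $\mu_z$ be the image of $\mu$ under the map $y\mapsto M(y-z)$. In $B_4$ its density is $e^{nw_z}$, where
$$w_z(x):=u\Big(z+\frac xM\Big)-\log M+\frac1n\log\frac{V(z+x/M)}\gamma.$$
By \eqref{keyest} with $r=1/M$ we have $\int(1+|y|^2)^{-1}d\mu_z\le C$. By \eqref{split}, up to a constant $w_z-L(\mu_z|_{B_4})$ equals
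$$\Big(\psi+\frac{\log V}n\Big)\Big(z+\frac xM\Big)+\frac12\int_{B_4}\log(1+|x-y|^2)d\mu_z(y)+\frac12\int_{\R^n\setminus B_4}\log\Big(1+\frac1{|x-y|^2}\Big)d\mu_z(y).$$
Each term has bounded gradient in $B_3$. Therefore Proposition \ref{local} applies to $w_z$, with $C_0$ independent of $z$, $u$ and $M$.

Let $E:=\{z\in\Omega_1:w_z(0)\ge\lambda_0\}$. In $\Omega_1\setminus E$ we have $u\le\log M+C$. Scaling back, to each $z\in E$ there corresponds a point $x(z)\in B_{\rho/(4M)}(z)$ such that, with $\ve(z):=e^{-u(x(z))}\le Ce^{-\lambda_0}/M$,
\begin{equation}\label{back}
|u-\eta_{\ve(z),x(z)}|\le C\ \text{ in }B_{\rho/M}(x(z)),\qquad\big|\mu(B_{\rho/M}(x(z)))-2\big|\le C\sqrt{M\ve(z)}.
\end{equation}
Among the points $x(z)$ choose a maximal family $x_1,\dots,x_N$ with mutual distances at least $\rho/(2M)$, and set $c:=\rho/4$. The balls $D_i=B_{c/M}(x_i)$ are disjoint and contained in $\Omega_2$, and the balls $B_{\rho/M}(x_i)$ cover $E$. From \eqref{back} we get the first half of (b). We also get (c), because $\mu(B_{\rho/M}(x_i)\setminus D_i)\le C(M\ve_i)^n$. Increasing $\lambda_0$ if necessary, we have $\ve_i\le1/M$ and $\mu(D_i)\ge1$, whence $N\le CM$.

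By \eqref{back}, $u\le\log M+C$ in $B_{\rho/M}(x_i)\setminus B_{c/(2M)}(x_i)$. So if $x\in\Omega_0\setminus\bigcup_iD_i$, or if $x\in\de D_i$ for some $i$, then $e^{nu}\le CM^n$ in $B_{c/(2M)}(x)$. For such $x$, \eqref{split} and \eqref{keyest} with $r=1/M$ give $0\le u(x)-\psi(x)\le C$. This proves (a). On $\de D_i$ we have $u=\log(M^2\ve_i)+O(1)$, so it also proves the second half of (b).

To obtain \eqref{psi} on $\R^n$, multiply $\psi$ by a fixed function in $C_c^\infty(\Omega_3,[0,1])$ equal to $1$ on $\Omega_2$. The bound $|u|\le CM$ in $\Omega_0$ follows from \eqref{psi}, (a) and (b).\hfill$\square$

\section{Proof of Theorem \ref{trm2}}\label{sec3}

For $|y|=s$, let $G(r,s)$ be the mean of $\log|x-y|$ over the sphere $|x|=r$. This function is symmetric in $r$ and $s$. Since $\log|x|$ is subharmonic, and by Jensen's inequality,
\begin{equation}\label{means}
\log\max\{r,s\}\le G(r,s)\le\frac12\log(r^2+s^2).
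\end{equation}

\noindent\emph{Proof of \eqref{harnack}.} Fix an open set $\Omega_0$ with $K\subset\Omega_0\subset\subset\Omega$ and let $I:=\inf_\Omega u$. If $I\geq0$, Theorem \ref{trm1} with $M=2$ gives $I\le C$. In any case we can take $M:=2+(1+|\Omega|)|I|$, and then $I+2\log M\le C$. Hence there is nothing to prove if $\sup_Ku\le2\log M+C$.

Otherwise, by Theorem \ref{trm1}, the maximum over $K$ is attained in some $D_i$, and
$$\sup_Ku\le\log\frac1{\ve}+C,\qquad\ve:=\ve_i\le M^{-2}.$$
We use the notation of Section \ref{sec2}. By (b) and (c),
$$\mu(B_t(x_i))\ge2-C\ve^{1/4}-C(\ve/t)^n\quad\text{for all }t\ge\ve.$$
Since $\ve^{1/4}\log\frac1\ve\le C$, it follows that for $0<r\le d$
$$\int\log^+\frac r{|y-x_i|}d\mu(y)=\int_0^r\mu(B_t(x_i))\frac{dt}t\ge2\log\frac r\ve-C.$$
Now average $u=L\mu+h$ over $\de B_r(x_i)$. The linear part of $h$ at $x_i$ has mean zero, so the mean of $h$ is at most $h(x_i)+CMr^2$. With \eqref{means} we obtain
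$$I\le u(x_i)-2\log\frac r\ve+CMr^2+C=\log\ve-2\log r+CMr^2+C.$$
The choice $r=dM^{-1/2}$ gives $\log\frac1\ve+I\le\log M+C$, and \eqref{harnack} follows.\hfill$\square$

\begin{rmk}
For $m=1$ the function $h$ is harmonic and the term $CMr^2$ is absent. Taking $r=d$ we recover \eqref{BLS}.
\end{rmk}

\noindent\emph{Proof of \eqref{sharp}.} Let $\lambda$ be large, $\ve:=e^{-\lambda}$ and $\beta:=\lambda/4$. In the spirit of the fixed point arguments of \cite{hydvol}, consider
$$\mathcal Tv(x):=\lambda-\frac1\gamma\int_{B_1}\log\frac{|x-y|}{|y|}\,e^{n(v(y)+\beta|y|^2)}dy$$
on the closed convex set of radial functions $v\in C^0(\overline B_1)$ with $v\le\lambda$. By \eqref{means}, $\mathcal T$ maps this set into itself. It is continuous and its image is bounded in $C^1(\overline B_1)$, so by Schauder's theorem it has a fixed point $v$.

Since $m\ge2$, the function $u:=v+\beta|x|^2$ solves $(-\Delta)^mu=e^{nu}$ in $B_1$, where it is smooth, and $u(0)=\lambda$. Being radial and superharmonic, $v$ is non-increasing in $|x|$. Let $\mu$ now be the restriction of $\gamma^{-1}e^{nu}dx$ to $B_1$, and let $\kappa:=\mu(B_1)$. We have
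$$\frac12\log\Big(1+\frac{|x|^2}{|y|^2}\Big)\le\frac12\log\Big(1+\frac{|x|^2}{\ve^2}\Big)+\log^+\frac\ve{|y|},$$
and $u\le\lambda+1$ in $B_\ve$. Hence the upper bound in \eqref{means} gives
\begin{equation}\label{vlow}
v(x)\ge\lambda-\frac\kappa2\log\Big(1+\frac{|x|^2}{\ve^2}\Big)-C.
\end{equation}
Integrating by parts in $B_1$, where the boundary term is positive, and symmetrizing as in Proposition \ref{poho}, we find
$$-\kappa\le\int x\cdot\nabla u\,d\mu=2\beta\int|x|^2d\mu-\frac{\kappa^2}2.$$
So $\kappa\le2+\lambda$, and by \eqref{vlow} we can apply Theorem \ref{trm1} with $\Omega_0=B_{1/2}$ and $M=C\lambda^2$.

As $u(0)=\lambda$, the origin lies in some $D_i$, and there $u\le\lambda+1$. By (b) it follows that $\ve/C\le\ve_i\le C\ve$ and $|x_i|\le C\ve$. Again by (b), $v\le-\lambda+C\log\lambda$ for $|x|=c/(2M)$. By monotonicity $u\le-\lambda/2$ in $B_1\setminus D_i$. Together with (c) this gives $\kappa\le2+1/\lambda$, and \eqref{vlow} improves to
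$$u(x)\ge-\lambda-\log(\ve^2+|x|^2)+\beta|x|^2-C\ge-\lambda+\log\lambda-C\quad\text{in }B_1,$$
where we used $\beta t-\log t\ge\log\beta$ for $t>0$. Thus $-\lambda+\log\lambda-C\le\inf_{B_1}u\le-\lambda/2$. Letting $\lambda=k\to\infty$ we obtain \eqref{sharp}.\hfill$\square$

\section{Proof of Theorem \ref{trm3}}\label{sec4}

For each open $\Omega_0\subset\subset\Omega$ we apply Theorem \ref{trm1} on a slightly larger relatively compact domain, with $M=C\beta_k$. We call $\psi_k$ the resulting function. If $(\beta_k)$ is bounded, then $(u_k)$ is locally bounded, and (i) follows from elliptic estimates. So assume $\beta_k\to\infty$.

\medskip

\noindent\emph{Step 1.} By (b) we have $|u_k-\psi_k|\le C+2|\log(M|x-x_i|)|$ in $D_i$. With (a) and $N\le CM$ this gives $\|u_k-\psi_k\|_{L^p(\Omega_0)}\le C(p)$ for every $p<\infty$. By \eqref{psi}, a subsequence of $\psi_k/\beta_k$ converges uniformly on $\overline\Omega_0$ to a Lipschitz function $\varphi\le0$. A diagonal argument yields $u_k/\beta_k\to\varphi$ in $L^p_{\loc}(\Omega)$.

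The non-negative measures $\beta_k^{-1}V_ke^{nu_k}dx=(-\Delta)^m(u_k/\beta_k)$ converge to $(-\Delta)^m\varphi$ as distributions, hence as measures. By \eqref{morrey} we have $\nu(B_r)\le Cr$ locally, so $\nu$ has no atoms.

\medskip

\noindent\emph{Step 2.} Let $\Omega_0\subset\subset\Omega_0'\subset\subset\{\varphi<0\}$, and take $c>0$ so small that $\varphi\le-4c$ in $\Omega_0'$. Apply Theorem \ref{trm1} with $\Omega_0'$ in place of $\Omega_0$, and let $S_k$ consist of the centres $x_i$ of the balls $D_i$ that meet $\Omega_0$. For $c$ small they are at mutual distance at least $c/\beta_k$. By (b)
$$u_k(x_i)=-\psi_k(x_i)+2\log M+O(1)=\beta_k(|\varphi(x_i)|+o(1)),$$
so $\ve_i\le e^{-3c\beta_k}$ for $k$ large.

By (a) we have $u_k\le-3c\beta_k$ in $\Omega_0\setminus\bigcup_iD_i$. By (b) and (c), for $x_i\in S_k$,
$$\int_{D_i\setminus B_{r_k}(x_i)}e^{nu_k}dy\le Ce^{-2nc\beta_k},\qquad\bigg|\int_{D_i}V_ke^{nu_k}dy-\Lambda_1\bigg|\le C\beta_k^{1/2}e^{-3c\beta_k/2}.$$
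Summing over at most $C\beta_k$ points we obtain \eqref{quant}.

\medskip

\noindent\emph{Step 3.} Let $d\sigma_k:=\gamma^{-1}\chi V_ke^{nu_k}dx$ and $h_k:=u_k-L\sigma_k$. Then $\sigma_k/\beta_k\rightharpoonup\chi\nu$ and $h_k/\beta_k\to\varphi-L(\chi\nu)$ in $L^1_{\loc}(\Omega)$. Near the support of $X$ the functions $h_k$ are polyharmonic, so there the convergence holds in $C^1$.

Write \eqref{virial} for $\sigma_k$, with $H=h_k+\frac1n\log(V_k/\gamma)$, and divide by $\beta_k^2$. The terms containing $\diver X$ and $\nabla\log V_k$ tend to $0$. The kernel $K_X$ is bounded, and continuous off the diagonal, which is a null set for $\nu\otimes\nu$. Passing to the limit we obtain \eqref{equil}.\hfill$\square$

\medskip

\noindent\emph{Proof of Corollary \ref{cor}.} Let $0<r<R$ with $B_R(z)\subset\subset\Omega$. By \eqref{Delta-}, the mean $\bar u_k(s)$ of $u_k$ over $\de B_s(z)$ satisfies $\bar u_k'(s)\ge-Cs^{1-n}$. Hence
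$$\bar u_k(s)\ge-Cb_k\quad\text{for }r\le s\le R,\qquad b_k:=1+\|u_k\|_{L^1(B_r(z))}.$$
Let $\chi\in C_c^\infty(\Omega,[0,1])$ be radial about $z$, positive in $B_R(z)$ and zero elsewhere. Since $|u_k|=2u_k^+-u_k$, the inequalities \eqref{test} give
$$\int\chi^n|u_k|dx\le2\int\chi^nu_k^+dx+Cb_k\le C\Big(\int\chi^n|u_k|dx\Big)^{1/2}+Cb_k.$$
Therefore $\|u_k\|_{L^1(B_{R'}(z))}\le C(R')b_k$ for every $R'<R$. Using chains of balls we conclude that $u_k/\beta_k$ is bounded in $L^1_{\loc}(\Omega)$.

In case (ii) we have $\|\varphi\|_{L^1(B)}=1$ and $\varphi\le0$, and $\Delta\varphi\ge0$ by \eqref{Delta-}. The strong maximum principle gives $\varphi<0$.\hfill$\square$

\section{Proof of Theorem \ref{trm4}}\label{sec5}

We place bubbles at a critical point of a logarithmic energy, as is done for a fixed number of bubbles in \cite{BP} and \cite{CMM}. Since we allow $V_k$ to vary slightly, no linear theory is needed. To lighten the notation we omit the dependence of the points on $k$.

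\begin{prop}\label{glue}
Let $\Omega$ be bounded and $\beta_k\to\infty$. Let $h_k$ satisfy $\Delta^mh_k=0$ near $\overline\Omega$ and $\|h_k\|_{C^2(\overline\Omega)}\le C\beta_k$. Let $x_1,\dots,x_N$, with $N\le C\beta_k$, lie in a fixed compact subset of $\Omega$, and set
$$R_i(x):=h_k(x)-2\sum_{j\ne i}\log|x-x_j|.$$
Assume that for some $c_0\geq c_1>0$, uniformly in $i$:
\begin{itemize}
\item[(1)] $|x_i-x_j|\ge e^{-o(\beta_k)}$ for $j\neq i$;
\item[(2)] $\nabla R_i(x_i)=0$ and $R_i(x_i)=-(c_0+o(1))\beta_k$;
\item[(3)] $R_i(x)\le-c_1\beta_k$ for all $x\in\Omega$ with $|x-x_i|=\min_j|x-x_j|$.
\end{itemize}
Then there are smooth solutions $u_k$ of \eqref{eq}, with curvatures $V_k\to(n-1)!$ in $C^1(\overline\Omega)$, such that uniformly in $\Omega$
$$u_k=h_k-\sum_i\log(\ve_i^2+|x-x_i|^2)+o(1),\qquad\ve_i:=\tfrac12e^{R_i(x_i)}.$$
Moreover $u_k=h_k+L\mu_k$, where $\mu_k$ is the restriction of $\gamma^{-1}V_ke^{nu_k}dx$ to $\Omega$, and $\mu_k(\Omega)=2N+o(1)$.
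\end{prop}

\begin{proof}
Set $w:=h_k-\sum_i\log(\ve_i^2+|x-x_i|^2)$, $\eta_i:=\eta_{\ve_i,x_i}$ and $\alpha:=(n-1)!/\gamma$. We have $L(\alpha e^{n\eta_i})=-\log(\ve_i^2+|x-x_i|^2)$, because the difference is polyharmonic in $\R^n$ and vanishes at infinity. Define
$$E:=\alpha\Big(e^{nw}\mathbf 1_\Omega-\sum_ie^{n\eta_i}\Big),\qquad u_k:=w+LE=h_k+L(\alpha e^{nw}\mathbf 1_\Omega).$$
Then $u_k$ solves \eqref{eq} with $V_k=(n-1)!\,e^{-nLE}$. It remains to show that $\|E\|_{L^1(\R^n)}\to0$ and that $LE\to0$ in $C^1(\overline\Omega)$.

Let $\rho:=e^{-c_1\beta_k/4}$. For $k$ large the balls $B_\rho(x_i)$ are disjoint and contained in $\Omega$. In $B_\rho(x_i)$
$$w-\eta_i=R_i(x)-R_i(x_i)-\sum_{j\ne i}\log\Big(1+\frac{\ve_j^2}{|x-x_j|^2}\Big).$$
By (1) and (2) we have $|\nabla^2R_i|\le e^{o(\beta_k)}$ in this ball, and $\ve_j\le e^{o(\beta_k)}\ve_i$. Hence there
$$|w-\eta_i|\le e^{o(\beta_k)}(\ve_i^2+|x-x_i|^2)\le1.$$
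In $\Omega\setminus\bigcup_iB_\rho(x_i)$ we have $w\le-c_1\beta_k/2$ by (3). Outside $B_\rho(x_j)$ we have $e^{n\eta_j}\le C\ve_j^n\rho^{-2n}(1+|x|)^{-2n}$. Therefore, for $k$ large,
$$|E|\le e^{o(\beta_k)}\sum_i\frac{\ve_i^n\,\mathbf 1_{B_\rho(x_i)}}{(\ve_i^2+|x-x_i|^2)^{n-1}}+\frac{e^{-c_1\beta_k/2}}{(1+|x|)^{2n}}.$$
By scaling, the convolution of $\ve^n(\ve^2+|x|^2)^{1-n}$ with $|x|^{-1}$ is at most $C\ve$. It follows that, uniformly for $x\in\overline\Omega$,
$$\int\big(|x-y|^{-1}+\log(2+|y|)\big)|E(y)|dy\le e^{o(\beta_k)}\sum_i\ve_i+Ce^{-c_1\beta_k/2}\to0.$$
Up to a constant, the left-hand side bounds $\|E\|_{L^1}$, $|LE(x)|$ and $|\nabla LE(x)|$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{trm4}.} After multiplying $\varphi$ by a positive constant we can assume that $(-\Delta)^m\varphi=2\gamma\sigma$, with $\sigma$ a probability measure. Then $h:=\varphi-2L\sigma$ is polyharmonic near $\overline\Omega$, and $L\sigma$ is continuous. Let $-c_0:=\min_{\overline\Omega}\varphi$. We take $\beta_k=N=k$ and $h_k=kh$. As points we take weighted Fekete points, that is, a minimizer in $\overline\Omega^k$ of
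$$W(x_1,\dots,x_k):=\sum_{i}\sum_{j\ne i}\log\frac1{|x_i-x_j|}+k\sum_ih(x_i).$$
In particular $x_i$ minimizes $R_i$ on $\overline\Omega$. For $\rho>0$ let $L_\rho$ be defined like $L$, with $\max\{\rho,|x-y|\}$ in place of $|x-y|$.

\medskip

\noindent\emph{Step 1.} We claim that $\sigma_k:=\frac1k\sum_i\delta_{x_i}\rightharpoonup\sigma$. The argument is classical, see \cite{ST}. For a probability measure $\tau$ on $\overline\Omega$ let $\mathcal I(\tau):=\int(L\tau+h)d\tau$. Integrating $W$ against $\sigma^{\otimes k}$ gives $\min W\le k^2(\mathcal I(\sigma)+o(1))$. On the other hand, for each $\rho$,
$$k^{-2}\min W\ge\int(L_\rho\sigma_k+h)\,d\sigma_k-\frac1k\log\frac1\rho.$$
So every weak limit $\tau$ of $(\sigma_k)$ satisfies $\mathcal I(\tau)\le\mathcal I(\sigma)$. Since $\varphi=-c_0$ on the support of $\sigma$,
$$\mathcal I(\tau)-\mathcal I(\sigma)=\int(\varphi+c_0)\,d\tau+\int L(\tau-\sigma)\,d(\tau-\sigma).$$
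The first term is non-negative. The second is positive unless $\tau=\sigma$, because $\log\frac1{|x|}=\frac12\int_0^\infty(e^{-t|x|^2}-e^{-t})\frac{dt}t$ and Gaussian kernels are strictly positive definite. This proves the claim.

\medskip

\noindent\emph{Step 2.} By minimality and Step 1, uniformly in $i$,
\begin{equation}\label{Ri}
R_i(x_i)\le\int R_i\,d\sigma=2\sum_{j\ne i}L\sigma(x_j)+k\int h\,d\sigma=-c_0k+o(k).
\end{equation}
On $\overline\Omega$ we have $L_\rho\sigma_k\to L_\rho\sigma$ uniformly as $k\to\infty$. By Dini's theorem, $L_\rho\sigma\to L\sigma$ uniformly as $\rho\to0$. Hence we can choose $\rho_k\to0$ so slowly that $\log\rho_k=o(k)$ and that, for both $\rho=\rho_k$ and $\rho=2\rho_k$,
\begin{equation}\label{Ri2}
R_i(x)=k\varphi(x)+2\sum_{j\ne i}\log^+\frac\rho{|x-x_j|}+o(k)
\end{equation}
uniformly in $i$ and $x\in\overline\Omega$. Comparing \eqref{Ri} with \eqref{Ri2} at $x=x_i$, and recalling that $\varphi\ge-c_0$, we find
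$$\varphi(x_i)=-c_0+o(1),\qquad\sum_{j\ne i}\log^+\frac{2\rho_k}{|x_i-x_j|}=o(k).$$
The first relation shows that the points stay in a compact subset of $\Omega$, so $\nabla R_i(x_i)=0$. Thus (1) and (2) hold.

If $|x-x_i|=\min_j|x-x_j|$, then $|x-x_j|\ge|x_i-x_j|/2$ for every $j$. So \eqref{Ri2} with $\rho=\rho_k$ gives $R_i(x)=k\varphi(x)+o(k)$, and (3) holds because $\max_{\overline\Omega}\varphi<0$. Proposition \ref{glue} now provides solutions with $u_k/k\to h+2L\sigma=\varphi$ in $L^1(\Omega)$.\hfill$\square$

\begin{rmk}
An example for Theorem \ref{trm4} is $\varphi=L\sigma+\frac14|x|^2-b$ on $B_2$, where $\sigma$ is the uniform probability measure on $\de B_1$ and $b$ is large. Indeed $|x|^{-2}$ is superharmonic for $n\ge4$. Hence $\Delta\varphi$, and with it $\varphi'(r)/r$, is non-decreasing in $r=|x|$, strictly so for $r>1$. Moreover $\varphi'(1)=0$.
\end{rmk}

\begin{rmk}
Let $m\ge2$ and $\Omega=B_2$. Let $x_1,\dots,x_k$ be the vertices of a regular polygon inscribed in a circle with centre $0$ and radius $t$, where $t=1$ or $t=k^{-1/2}$. Set $\beta_k:=k/t^2$ and $h_k:=\frac{k-1}{2t^2}|x|^2-4\beta_k$. We have
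$$\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|^2}=\frac{k-1}{2t^2}x_i,\qquad\prod_{j\ne i}|x_i-x_j|=kt^{k-1}.$$
These identities give (2). Together with $|x-x_j|\ge|x_i-x_j|/2$ they also give (3), and (1) is clear. So Proposition \ref{glue} applies.

For $t=1$ we get $\|u_k^-\|_{L^1(\Omega)}$ of order $k$, and $k$ bubbles spaced at distance of order $1/k$ along a circle. In the plane of this circle the limit is $\varphi=\frac12|x|^2-4-2\log^+|x|$, which is not $C^1$. This proves the optimality statements made after Theorem \ref{trm1}, and shows that the Lipschitz regularity in Theorem \ref{trm3} is optimal too.

For $t=k^{-1/2}$ and $k$ large, the formula $u_k=h_k+L\mu_k$ gives
$$(\Delta u_k)^-(x)\le(n-2)\int_{B_{2t}(x)}\frac{d\mu_k(y)}{|x-y|^2}.$$
Hence $\|(\Delta u_k)^-\|_{L^1(\Omega)}\le Ckt^{n-2}\le C$. So \eqref{Delta-} holds although the volume diverges.
\end{rmk}

\section{Some open questions}\label{sec6}

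\noindent\emph{1) Which limits occur?} Let $\varphi<0$ be locally Lipschitz, with $(-\Delta)^m\varphi=\gamma\nu\ge0$, and assume \eqref{equil}. Is $\varphi$ the limit of a sequence as in Theorem \ref{trm3}? Theorem \ref{trm4} only covers minimizing equilibria. Can one take $V_k$ constant there?

\medskip

\noindent\emph{2) Rougher curvatures.} Without a bound on $\nabla V$ bubbles can cluster, see \cite{che}. What replaces the scale $1/M$ in Theorem \ref{trm1} when $V$ is only H\"older continuous?

\medskip

\noindent\emph{3) Curvatures with zeros.} Positivity of $\mu$ is essential in \eqref{lower}. Is there an analogue of \eqref{morrey} near a non-degenerate zero of $V$?

\begin{thebibliography}{99}\small
\bibitem{ARS} Adimurthi, F. Robert, M. Struwe, \emph{Concentration phenomena for Liouville's equation in dimension four}, J. Eur. Math. Soc. 8 (2006), 171--180.
\bibitem{BP} S. Baraket, F. Pacard, \emph{Construction of singular limits for a semilinear elliptic equation in dimension 2}, Calc. Var. Partial Differential Equations 6 (1998), 1--38.
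\bibitem{BLS} H. Brezis, Y.Y. Li, I. Shafrir, \emph{A sup+inf inequality for some nonlinear elliptic equations involving exponential nonlinearities}, J. Funct. Anal. 115 (1993), 344--358.
\bibitem{BM} H. Brezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.
\bibitem{CF} L. Caffarelli, A. Friedman, \emph{The obstacle problem for the biharmonic operator}, Ann. Scuola Norm. Sup. Pisa 6 (1979), 151--184.
\bibitem{CL} C.-C. Chen, C.-S. Lin, \emph{A sharp sup+inf inequality for a nonlinear elliptic equation in $\R^2$}, Comm. Anal. Geom. 6 (1998), 1--19.
\bibitem{che} X. Chen, \emph{Remarks on the existence of branch bubbles on the blowup analysis of equation $-\Delta u=e^{2u}$ in dimension two}, Comm. Anal. Geom. 7 (1999), 295--302.
\bibitem{CMM} M. Clapp, C. Mu\~noz, M. Musso, \emph{Singular limits for the bi-Laplacian operator with exponential nonlinearity in $\R^4$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 1015--1041.
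\bibitem{DR} O. Druet, F. Robert, \emph{Bubbling phenomena for fourth-order four-dimensional PDEs with exponential growth}, Proc. Amer. Math. Soc. 134 (2006), 897--908.
\bibitem{hydvol} A. Hyder, \emph{Conformally Euclidean metrics on $\R^n$ with arbitrary total $Q$-curvature}, Anal. PDE 10 (2017), 635--652.
\bibitem{hyd} A. Hyder, \emph{Concentration phenomena to a higher order Liouville equation}, arXiv:2001.08334.
\bibitem{HIM} A. Hyder, S. Iula, L. Martinazzi, \emph{Large blow-up sets for the prescribed $Q$-curvature equation in the Euclidean space}, arXiv:1610.06820.
\bibitem{HM} A. Hyder, L. Martinazzi, \emph{Gluing metrics with prescribed $Q$-curvature and different asymptotic behaviour in high dimension}, arXiv:1804.09261.
\bibitem{joh} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998), 151--204.
\bibitem{KPV} M. Kowalczyk, A. Pistoia, G. Vaira, \emph{Maximal solution of the Liouville equation in doubly connected domains}, J. Funct. Anal. 277 (2019), 2997--3050.
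\bibitem{Li} Y.Y. Li, \emph{Harnack type inequality: the method of moving planes}, Comm. Math. Phys. 200 (1999), 421--444.
\bibitem{LS} Y.Y. Li, I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. 43 (1994), 1255--1270.
\bibitem{LW} C.-S. Lin, J. Wei, \emph{Sharp estimates for bubbling solutions of a fourth order mean field equation}, Ann. Sc. Norm. Super. Pisa 6 (2007), 599--630.
\bibitem{mal} A. Malchiodi, \emph{Compactness of solutions to some geometric fourth-order equations}, J. Reine Angew. Math. 594 (2006), 137--174.
\bibitem{mar1} L. Martinazzi, \emph{Classification of solutions to the higher order Liouville's equation on $\R^{2m}$}, Math. Z. 263 (2009), 307--329.
\bibitem{mar3} L. Martinazzi, \emph{Concentration-compactness phenomena in the higher order Liouville's equation}, J. Funct. Anal. 256 (2009), 3743--3771.
\bibitem{mar4} L. Martinazzi, \emph{Quantization for the prescribed $Q$-curvature equation on open domains}, Commun. Contemp. Math. 13 (2011), 533--551; arXiv:1003.4000.
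\bibitem{rob} F. Robert, \emph{Quantization effects for a fourth-order equation of exponential growth in dimension 4}, Proc. Roy. Soc. Edinburgh Sect. A 137 (2007), 531--553.
\bibitem{ST} E.B. Saff, V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.
\bibitem{SS} E. Sandier, S. Serfaty, \emph{Limiting vorticities for the Ginzburg--Landau equations}, Duke Math. J. 117 (2003), 403--446.
\bibitem{sch} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995), 1077--1104.
\bibitem{sha} I. Shafrir, \emph{A sup+inf inequality for the equation $-\Delta u=Ve^u$}, C. R. Acad. Sci. Paris S\'er. I 315 (1992), 159--164.
\bibitem{xu} X. Xu, \emph{Uniqueness and non-existence theorems for conformally invariant equations}, J. Funct. Anal. 222 (2005), 1--28.
\end{thebibliography}

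\end{document}
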